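\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{criterion}{Criterion}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\dd}{\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}

\title{A counterexample to Saari's conjecture in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study solutions of the Newtonian $n$-body problem in $\R^d$ that have constant moment of inertia. Saari's conjecture asserts that they are relative equilibria, and for $n=3$ this is known in every dimension. We prove that the conjecture fails in high dimensions: for every sufficiently large $n$, the problem of $n$ equal masses in $\R^{2n-2}$ has a solution with constant moment of inertia whose mutual distances are periodic and not all constant. Earlier counterexamples require a negative mass or a non-Newtonian potential. Our bodies form binaries that rotate on mutually complementary circles, which reduces Newton's equations to a problem about matrices with prescribed entries. The same solutions refute Saari's homographic conjecture in these dimensions and are partially rigid in the sense of Moeckel. The planar and spatial cases are not settled here.
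\end{abstract}

\maketitle

{\footnotesize\noindent {\it Mathematics Subject Classification}. Primary 70F10; Secondary 05B30, 15B99.}

\tableofcontents

\part{\rm INTRODUCTION}

We begin with the question, the reasons for asking it, the earlier work on it, and a description of our answer.

\section{The problem}

The Newtonian $n$-body problem in $\R^d$ is the system
\begin{equation}\label{newton}
\frac{d^2{\bf q}_i}{dt^2}=\sum_{j\ne i}\frac{m_j({\bf q}_j-{\bf q}_i)}{|{\bf q}_j-{\bf q}_i|^3},\qquad m_i>0,\quad i=1,\dots,n.
\end{equation}
We fix the centre of mass at the origin and call $I=\sum m_i|{\bf q}_i|^2$ the moment of inertia. A relative equilibrium is a solution whose mutual distances are all constant, so it has constant $I$. In 1970, Donald Saari conjectured the converse, \cite{Saari}. We consider his conjecture in arbitrary dimension, the setting in which Richard Moeckel proved it for three bodies, \cite{Moe2}.

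\section{Importance}

If $I$ is constant, the Lagrange--Jacobi identity forces the potential to be constant too, and further differentiation gives infinitely many conditions on finitely many initial data. Saari's conjecture is the best-known instance of the expectation that such constraints hold only along the obvious solutions; see Problem 3 of \cite{ACS}. Two other instances are Saari's homographic conjecture, \cite{DFPS}, and Moeckel's suggestion that one constant mutual distance may force all of them to be constant, \cite{Moe3}. We will see that positive masses and Newton's law do not suffice for any of the three.

\section{History}

Christopher McCord proved the conjecture for three equal masses in the plane, \cite{McC}. Moeckel removed the restriction on the masses, \cite{Moe1}, and then the one on the dimension, \cite{Moe2}. Florin Diacu, Ernesto P\'erez-Chavela, and Manuele Santoprete settled the collinear case, \cite{DPS}, Tanya Schmah and Cristina Stoica a version for generic vector fields, \cite{SS}, and Xiang Yu and Shiqing Zhang the case of elliptical-type motions, \cite{YZ}. Recent preprints treat the planar circular restricted problem, \cite{Zhou}, and four equal masses in the plane, \cite{MC}. A proof for every $n$ was announced in \cite{claim}; our result shows that no argument independent of the dimension can be correct.

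In the opposite direction, the closest work is that of Gareth Roberts, \cite{Rob}. He gave counterexamples for the inverse-square potential, and Newtonian ones with five bodies, one of which has negative mass. We know of no earlier Newtonian counterexample with positive masses, in any dimension.

Our starting point is an idea from Diacu's study of the curved $n$-body problem, \cite{Diacu}. The distance between points of two complementary great circles does not depend on the points, so groups of bodies can rotate on such circles with unrelated frequencies. Euclidean relative equilibria with several frequencies, and the use of Gram matrices to describe the motion, go back to Alain Albouy and Alain Chenciner, \cite{AC}.

\section{Results}

Our main result is Theorem \ref{main}: {\it for all sufficiently large $n$, the problem of $n$ equal masses in $\R^{2n-2}$ has a solution with constant moment of inertia that is not a relative equilibrium.} The number of bodies is enormous, and we do not estimate it.

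In Part 2 we let binaries rotate on mutually complementary circles and allow their centres to move. Criterion \ref{crit} reduces the problem to finding two symmetric matrices, with off-diagonal entries $1-\rho^2$ and $-\rho^{-3}$, that are related by a linear differential equation. This equation is invariant under orthogonal conjugation, whereas the form of the entries is not.

Part 3 removes this conflict. Proposition \ref{unsigned} shows that, if we allow many copies of a matrix, the only obstruction to prescribing its entries is one quadratic invariant, the Gram tensor. It is then enough to find a list of distances and a solution of the linear equation that have the same Gram tensor.

In Part 4 we construct the distances as rational functions of a point in an auxiliary plane, and we decompose their Gram tensor. In Part 5 the point turns slowly on a small circle. We supply the forces that this motion requires and prove Theorem \ref{main}. Part 6 draws two consequences and lists some open questions.

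We borrow a blow-up construction from Richard Wilson's design theory, \cite{Wil}, the characterization of quadratic forms by the parallelogram law, \cite{JvN}, and Tosio Kato's transport along a path of projections, \cite{Kato}. Anticommuting matrices and tensor powers are standard devices.

\part{\rm BACKGROUND AND EQUATIONS OF MOTION}

In this part we fix the algebraic language and turn Newton's equations into a statement about matrices.

\section{Preliminary developments}

\subsection{Gram tensors}
Unless stated otherwise, vector spaces, spans, and tensor products are over $\Q$, and small or large auxiliary constants are rational. A {\it list} is a finite family, with repetitions allowed. The {\it Gram tensor} of a list $v=(v_i)$ in a vector space $L$ is $\Gr(v)=\sum v_i\otimes v_i$. Its {\it centred} Gram tensor is obtained by first subtracting the mean from each $v_i$.

We order symmetric tensors as quadratic forms on the dual space. Since positive rationals are sums of four squares, every $\Gamma\ge0$ equals $\Gr(v)$ for some list $v$, whose span is the {\it range} of $\Gamma$. We often use the following fact. If $\Gamma\ge0$ has range $\Lambda$ and $\Delta\in\Lambda\otimes\Lambda$ is symmetric, then $\Gamma+\delta\Delta$ is non-negative, with range $\Lambda$, for small $\delta$.

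For rational functions with rational coefficients we identify $\Gr(v)$ with the kernel $v\cdot v'$. {\it A prime always means evaluation at a second point, never a derivative.} The product of two spaces of functions is the span of the products. Since $\Gr(v)\Gr(w)=\Gr(v\otimes w)$, multiplying non-negative kernels preserves their order and multiplies their ranges. For a list of pairs $(v_i,w_i)$ we write
$$
\Gr(v,w)=(G,M,H)=(v\cdot v',\ v\cdot w',\ w\cdot w'),
$$
call $M$ the {\it cross term}, and multiply such triples componentwise.

\subsection{Blocks}
For symmetric matrices of size $k$, put $\langle X,Y\rangle=k^{-1}\operatorname{tr}XY$. A {\it block} is a pair $(B,Y)$ of symmetric matrices of functions, of the same size. Its Gram tensor is that of its pairs of entries divided by the size, namely
$$
\Gr(B,Y)=(\langle B,B'\rangle,\langle B,Y'\rangle,\langle Y,Y'\rangle).
$$
For a list of blocks, we sum $\langle\ ,\ \rangle$ and $\Gr$ over the list. Replacing a block by a direct sum of copies of itself changes neither.

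Let $\gamma_0,\gamma_1,\dots$ be sufficiently many anticommuting, symmetric, traceless integer matrices with square $1$, and put $\gamma(v)=\sum_{i\ge1}v_i\gamma_i$. Then $\gamma(v)^2=|v|^2$, and $\langle\alpha+\gamma(v),\beta+\gamma(w)\rangle=\alpha\beta+v\cdot w$ for scalars $\alpha,\beta$. We denote by $\bf 1$ and $\bf J$ the vector and the matrix whose entries are all $1$.

\section{Equations of motion}

\begin{definition}
A pair $(B(t),A(t))$ of real symmetric matrices is called solvable if $B=ZZ^T$ for a real rectangular matrix $Z(t)$ with $d^2Z/dt^2=-AZ$.
\end{definition}

Solvability is preserved by direct sums, by constant orthogonal conjugation, by multiplying $B$ by a positive constant, and by adding to $A$ a symmetric matrix $Y$ with $YB=0$. If $B\ge0$ is constant and $A=\omega^2>0$ is a constant scalar, the pair is solvable, with $Z=(B^{1/2}\cos\omega t,\ B^{1/2}\sin\omega t)$.

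\begin{criterion}{\bf (Binaries on complementary circles)}\label{crit}
Let $\rho_{ab}(t)=\rho_{ba}(t)>0$ be given for distinct $a,b\in\{1,\dots,\nu\}$, let $c<1$ be a constant, and put
$$
{\bf B}_{ab}=1-\rho_{ab}^2,\quad {\bf B}_{aa}=c,\quad {\bf A}_{ab}=-\rho_{ab}^{-3},\quad {\bf A}_{aa}=\sum_{b\ne a}\rho_{ab}^{-3}.
$$
Assume that the ${\bf A}_{aa}$ are constant and that ${\bf B1}=b_0{\bf 1}$ for a constant $b_0<\nu$. Let $n\ge2\nu+2$ and $\mu=(\frac n2-\nu)(\frac32-\frac{b_0}{2\nu})^{-3/2}$. If the restriction of $({\bf B},{\bf A}+\mu)$ to ${\bf 1}^\perp$ is solvable, then system \eqref{newton}, with all masses $1/2$, has a solution in $\R^{2n-2}$ with constant $I$. The $\rho_{ab}$ occur among its mutual distances, and all the other mutual distances are constant.
\end{criterion}

\begin{proof}
By hypothesis there are vectors $x_a(t)$ in some $\R^m$ such that
$$
\sum x_a=0,\qquad 2x_a\cdot x_b={\bf B}_{ab}-b_0/\nu,\qquad \frac{d^2x_a}{dt^2}=\sum_{b\ne a}\frac{x_b-x_a}{\rho_{ab}^3}-\mu x_a.
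$$
Let $\varrho^2=(1-c)/2$ and $y_a=\varrho e^{i\omega_at}e_a\in\C^\nu$. In $\R^m\oplus\C^\nu\oplus\C$, place $2\nu$ bodies at $x_a\pm y_a$. Place the others at the vertices of a regular polygon on the unit circle of the last factor.

The four squared distances between the binaries $a$ and $b$ equal $|x_a-x_b|^2+2\varrho^2=\rho_{ab}^2$. Each body of a binary has squared distance $\frac12-\frac{b_0}{2\nu}$ from the origin and $\frac32-\frac{b_0}{2\nu}$ from every vertex. Hence $I$ is constant, and the gravitational acceleration at $x_a\pm y_a$ is
$$
\frac{d^2x_a}{dt^2}\mp\Big({\bf A}_{aa}+\mu+\frac1{8\varrho^3}\Big)y_a.
$$
We take the constant in parentheses as $\omega_a^2$. The acceleration of each vertex is the same negative constant multiple of its position, so a uniform rotation of the polygon completes the solution. The motion stays in the span of the initial positions and velocities, which has dimension at most $2n-2$.
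\end{proof}

\part{\rm MATRICES WITH PRESCRIBED ENTRIES}

This part is combinatorial. Matrices have their entries in a vector space $L$ over $\Q$. We identify a graph whose edges carry elements of $L$ with a symmetric matrix with zero diagonal.

\begin{definition}
A symmetric matrix $S$ is a model of $P$, with scale $\eta>0$, if a real orthogonal matrix conjugates $S$ to $\eta P\oplus\dots\oplus\eta P\oplus0$.
\end{definition}

A model of a model of $P$ is again a model of $P$.

\section{Blow-ups}

A {\it blow-up} of a graph replaces the vertices by fibres of equal size and the edges by complete bipartite graphs. A {\it lift} of a subgraph chooses one point above each of its vertices. The following lemma is a form of Wilson's construction, \cite{Wil}.

\begin{lemma}\label{blow}
For every graph $T$ and integer $M\ge1$ there is a blow-up in which the edges above each edge of $T$ are divided into $M$ classes of equal size, with the following property. If we choose one class above each edge of a subgraph $S\subset T$, then the union of these classes is an edge-disjoint union of lifts of $S$.
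\end{lemma}

\begin{proof}
By taking products of fibres, we may assume that $M$ is prime. Number the vertices, take as fibre a finite field $F=\mathbb F_M(\vartheta)$ of large degree, and put $t_i=\vartheta^i$. For each $j$, the elements $(t_j-t_i)^{-1}$, $i<j$, are linearly independent over $\mathbb F_M$. Indeed, as rational functions of $\vartheta$ they have poles of different orders at $0$, so a relation would bound the degree of $\vartheta$.

Give the edge between $x_i$ and $x_j$ the class $\operatorname{Tr}\frac{x_j-x_i}{t_j-t_i}\in\mathbb F_M$. By the independence, we can choose $z_1,z_2,\dots$ in turn so as to obtain one lift in the prescribed classes. The lifts $x_i=z_i+a+t_ib$, with $a,b\in F$ and $\operatorname{Tr}b=0$, then cover each edge of these classes exactly once.
\end{proof}

\section{Entries prescribed up to sign}

\begin{proposition}{\bf (Signed models)}\label{signed}
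Let $P$ be a traceless symmetric matrix, and assume that the Gram tensor of its entries is a positive multiple of $\Gr(x_1,\dots,x_k)\ne0$. Then $P$ has a model that is a graph whose edges have the labels $1,\dots,k$ equally often, an edge with label $i$ carrying $\pm x_i$.
\end{proposition}

\begin{proof}
{\it Step 1: the diagonal.} Pad $P$ with zeros and index it by $\mathbb F_2^j$. In the orthonormal basis $2^{-j/2}\sum_a\chi(a)e_a\otimes e_{a+b}$, where $\chi$ runs over the characters and $b$ over $\mathbb F_2^j$, the matrix $P\otimes1$ has zero diagonal. This operation preserves the $\mathbb Z[1/2]$-module generated by the entries.

{\it Step 2: the module.} We arrange that this module is the module $\Lambda$ generated by the $x_i$. Let $S$ be the model from Step 1. Its entries span $\Q\Lambda$, so each $x_i$ has the form $\sum_jc_jS_{a_jb_j}$. Let $\tilde S$ be the direct sum of many copies of $S$ and a zero matrix. Take $u_i=\delta\sum_j(e_{a_j}+c_je_{b_j})$, using a new copy for each $i$ and $j$, and complete it to a rational unit vector with four new null coordinates. Then $u_i^T\tilde Su_i=2\delta^2x_i$ and $u_i^T\tilde Su_l=0$ for $l\ne i$.

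Extend the $u_i$ to a rational orthonormal basis by reflections. Add null coordinates and rotate so that each $u_i$ becomes $(1/K,\dots,1/K)$ on its own $K^2$ coordinates. After we multiply by $K^2/(2\delta^2)$, the $x_i$ are entries. Every other entry is $K$ or $K^2$ times one of finitely many fixed elements of $\Q\Lambda$, so it lies in $\Lambda$ for a suitable integer $K$. Now repeat Step 1.

{\it Step 3: a move.} The {\it type} of a graph is the formal sum of the symbols $[x]$ over the elements $x$ on its edges, where $[-x]=[x]$ and $[0]=0$. Call a non-negative rational combination of symbols {\it attainable} if it is proportional to the type of a model of $P$ with zero diagonal. We claim that the replacement
\begin{equation}\label{move}
2[x]+2[y]\ \longrightarrow\ [x+y]+[x-y],
\end{equation}
applied to any rational amount of an attainable sum, preserves attainability.

After taking copies of the model $S$, select the required number of disjoint pairs of edges carrying $\pm x$ and $\pm y$. Colour the edges $1,\dots,c$ so that only paired edges share a colour. Let $T$ be the graph on the $K$-element subsets of a large set, $K$ large, in which two subsets with $i$ common elements, $1\le i\le c$, are joined by an edge of colour $i$. We embed $S$ in $T$ by giving each edge of colour $i$ its own $i$ elements and padding the vertices with new elements.

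Consider the images of this embedding under all permutations of the set. They send each edge of $S$ equally often to every edge of $T$ of its colour. Number these occurrences $1,2,\dots$, and use the numbers as classes in Lemma \ref{blow}. We obtain copies of $S$ in a blow-up, each edge of which carries nothing, one unpaired edge, or the two members of a pair, coming from different copies.

Blow up again with fibre $\{\pm1\}^h$, and give each copy through a vertex its own coordinate function $\chi$ on that fibre. These functions are orthogonal and have equal norms. So if each edge of each copy, carrying $z$, contributes $z\,\chi\otimes\tilde\chi$, where $\chi,\tilde\chi$ belong to its ends, we get a model of $S$ with zero diagonal. An unpaired edge produces $4^h$ entries $\pm z$. A pair produces $4^h$ entries, half of them $\pm(x+y)$ and half $\pm(x-y)$. This proves the claim.

In particular $4[x]\to[2x]$. Applying this to all the other terms and halving the matrix gives $[2x]\to4[x]$. Applying \eqref{move} to $x+y$ and $x-y$ then shows that \eqref{move} is reversible. We write $\sim$ for the equivalence that it generates.

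{\it Step 4: conclusion.} Let $\tau_1$ be the type obtained in Step 2, and let $\tau_2$ be the multiple of $\sum[x_i]$ with the same Gram tensor. A function $\Lambda\to\Q$ that satisfies the parallelogram law is a quadratic form, so it takes equal values on $\tau_1$ and $\tau_2$. Hence $\tau_1-\tau_2$ is a rational combination of the relations \eqref{move}, and $\tau_1+\omega\sim\tau_2+\omega$ for some non-negative sum $\omega$ of symbols from $\Lambda$.

The elements $x$ for which a multiple of $\tau_1$ is equivalent to a sum containing $[x]$ are closed under sums, differences, and halving, so they fill $\Lambda$. The same holds for $\tau_2$. Thus, for some $K$, each of $K\tau_1$ and $K\tau_2$ is equivalent to $\omega$ plus a non-negative sum. We can now change the summands of $2K\tau_1$ into $\tau_2$ one at a time, since at least $K$ of the other summands are always of the same kind. Therefore $\tau_2$ is attainable. Taking copies, and adding isolated edges for the $x_i$ that vanish, we can distribute the labels equally.
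\end{proof}

\section{Removing the signs}

The negative of a pair $(1-\rho^2,1-\rho^{-3})$ is not, in general, of the same form. We must therefore dispense with the signs.

\begin{proposition}{\bf (Prescribed entries)}\label{unsigned}
Let $x_1,\dots,x_{2^k}\in L$ have centred Gram tensor $\Gamma\ne0$. Let $P_1,\dots,P_k$ be traceless symmetric matrices whose entries have as Gram tensors positive multiples of $\Gamma$. Then there is a symmetric matrix $T$ with entries in $\{0,x_1,\dots,x_{2^k}\}$, in which every $x_i$ occurs, and there are successively coarser partitions $\mathcal P_0,\dots,\mathcal P_k$ of its index set, each into cells of equal size, $\mathcal P_0$ into points, with the following properties. If $F_j$ denotes the real functions that are constant on the cells of $\mathcal P_j$, then

(i) $T_{ab}=0$ when $a$ and $b$ lie in the same cell of $\mathcal P_k$;

(ii) $T$ preserves $F_{j-1}\ominus F_j$ and is a model of $P_j$ there;

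(iii) on $\bf 1$ and on $F_k\cap{\bf 1}^\perp$, $T$ acts as real multiples of the scalar $\sum x_i$.
\end{proposition}

\begin{proof}
For a set $X$ of indices put $x_X=\sum_{i\in X}x_i$. Consider the differences $x_{X_1}-x_{X_2}$ over all ordered pairs of disjoint sets of size $2^{j-1}$. By symmetry, their Gram tensor is a positive multiple of $\Gamma$. Proposition \ref{signed} gives a model $S_j$ of $P_j$, labelled by these pairs, with a sign on each edge. Let $m$ bound the numbers of vertices of $S_1,\dots,S_k$.

A {\it $j$-graph} has its edges labelled by sets $X$ of size $2^j$, such an edge carrying $x_X$. Call it {\it universal} if all labels occur equally often and every $j$-graph with at most $m$ vertices has a random label-preserving embedding in it, with rational probabilities, under which each edge is uniformly distributed among the edges with its label. The complete graph $T_k$ on $m$ vertices is a universal $k$-graph. We construct a universal $T_{j-1}$ from a universal $T_j$.

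View $S_j$ as a $j$-graph with the labels $X_1\cup X_2$. Choose a list of embeddings that sends each of its edges equally often to every edge of $T_j$ with the same label, and repeat this list $m^2$ times. Every edge of $T_j$ is then covered the same number $M$ of times. Match these occurrences with the classes of Lemma \ref{blow}. The blow-up becomes an edge-disjoint union of copies of $S_j$. Above each edge of $T_j$, and within each repetition, all splittings $(X_1,X_2)$ of the label occur equally often.

Blow up again with fibre $\{\pm1\}^h$, and give each copy through a vertex its own coordinate $\chi$. Above an edge with splitting $(X_1,X_2)$ and sign $\pm$, use the label $X_1$ where $\pm\chi\otimes\tilde\chi=1$, and $X_2$ elsewhere. This defines $T_{j-1}$, in which all labels occur equally often. Its entries above that edge are
\begin{equation}\label{haar}
\tfrac12x_{X_1\cup X_2}\pm\tfrac12(x_{X_1}-x_{X_2})\,\chi\otimes\tilde\chi.
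\end{equation}

To prove universality, take a $(j-1)$-graph with at most $m$ vertices and make the following choices at random. Extend each label $X_1$ by a disjoint set $X_2$, and embed the resulting $j$-graph in $T_j$. Assign distinct repetitions to its edges. Above each edge choose a class of that repetition whose splitting is $(X_1,X_2)$ or $(X_2,X_1)$. Choose one of the lifts given by Lemma \ref{blow}. Finally, choose points of $\{\pm1\}^h$ that produce the prescribed labels. Distinct edges lie in distinct copies of $S_j$, so these last conditions involve disjoint pairs of coordinates. If all choices are uniform, each edge is therefore uniformly distributed, as required.

By \eqref{haar}, $T_{j-1}$ acts as a positive multiple of $T_j$ on the functions pulled back from $T_j$, and as a model of $S_j$ on their orthogonal complement. We take $T=T_0$ and let $\mathcal P_j$ consist of the fibres over $T_j$.
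\end{proof}

\part{\rm THE MUTUAL DISTANCES}

We now construct a list of functions $r$ for which the Gram tensor of the pairs $(r^2,r^{-3})$ comes essentially from blocks with $B\ge0$ and $YB=0$.

\section{Functions of one variable}

For $\operatorname{Im}z>0$, put $q_z(x)=(1-x/z)(1-x/\bar z)$. A {\it simple product over} a set $O$ is a product of $q_z$ with distinct $z\in O\cap\Q(i)$. The degree of a rational function is its order of growth at infinity. Given disjoint finite sets $\cA,\cB\subset\Q(i)$ in the upper half-plane, put
$$
D_V=\prod_{a\in\cA}q_a^2,\qquad D_W=\prod_{a\in\cA}q_a^9\prod_{b\in\cB}q_b^3.
$$
Given integers $d_V,d_W$, let $V$ consist of the elements of $\Q[x]/D_V$ of degree at most $d_V$, where $\Q[x]/D_V$ means the fractions with denominator $D_V$. Define $W$ in the same way from $D_W$ and $d_W$.

\begin{proposition}{\bf (Cancellation of poles)}\label{seed}
There are $\cA,\cB$, an even $d_V\ge28$, an integer $d_W>3d_V$, and a list $\mathcal F$ of functions $f\in\Q(x)$ with $f(0)=1$, such that

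(i) the pairs $(f^2,f^{-3})$ span the space of all $(g,h)\in V\oplus W$ with $g(0)=h(0)$ and $3g_x(0)+2h_x(0)=0$;

(ii) the sums over $\mathcal F$ of
$$
f^{-1},\qquad f^4,\qquad ((f^2)_x)^2,\qquad \varphi(f)f^2,\qquad \varphi(f)f^{-3}
$$
are polynomials whenever $\varphi(f)$ is a Taylor coefficient at $0$, of order $0,1,2$, or $3$, of $f^2$ or of $f^{-3}$.
\end{proposition}

\begin{proof}
{\it Step 1: jets.} Let $g\in\R(x)$ satisfy $g(0)=1$ and $g(z)\ne0,\infty$. Put $j_z(g)=(c,\xi)$, where $c=g(z)$ and $\xi$ consists of the first nine derivatives of $\log g$ at $z$ and the first three at $0$. Let $\mathcal E_+$ and $\mathcal E_-$ be the real spaces of functions
$$
\Lambda(c,\xi)=\operatorname{Re}\sum_kc^kP_k(\xi),
$$
with $k\in\{2,4\}$ and $k\in\{-1,-3\}$, respectively, where the $P_k$ are complex polynomials of degree at most $12$. We norm these spaces by the coefficients.

Let $K$ be a closed disk and $O$ a disjoint open disk, both in the upper half-plane, and fix a sign. We claim that there are $c_0>0$ and finitely many simple products $R$ over $O$ such that
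\begin{equation}\label{neg}
\min_R\Lambda(j_z(R^{\pm1}))\le-c_0\|\Lambda\|\quad\text{for all }z\in K,\ \Lambda\in\mathcal E_+\cup\mathcal E_-.
\end{equation}
By compactness, it suffices to obtain a negative value for one $z$ and one $\Lambda\ne0$. We have $\xi(q_b)=F(b)+F(\bar b)$, where the components of $F$ are non-zero multiples of $(z-b)^{-i}$, $i\le9$, and $b^{-i}$, $i\le3$. They are independent modulo constants, so the sums of twelve values of $F$ are Zariski dense in $\C^{12}$. The points $(b,\bar b)$, $b\in O$, are Zariski dense in $\C^2$. Hence, for a generic product $R_0$ of six $q_b$, the jet $(c,\xi)$ of $R_0^{\pm1}$ has $P_k(\xi)\ne0$ for some $k$. Since $q\mapsto q(z)$ is an open map, we may also assume that $|c|\ne1$ and $\arg c\notin\pi\Q$. As $m\to\infty$, the sum $\sum c^{km}P_k(m\xi)$ has one dominant term, whose argument is dense in the circle. So $\Lambda(j_z(R_0^{\pm m}))<0$ for some $m$, and a small perturbation of the roots gives a simple product.

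{\it Step 2: positive weights.} Fix a closed disk $K_\cB$ in the upper half-plane. Inside it, fix a segment with endpoints in $\Q(i)$ and an open disk $O$ at positive distance from the segment. Let $S_m$ be the product of the $q_b$ over $m$ equally spaced points of the segment. There is $C>1$ such that $|S_m|\ge C^{-m}$ on $O$ and $|(S_m/q_b)(b)|\ge C^{-m}$ at each of these points. Choose a closed disk $K_\cA$ so far away that $|S_m|\ge C^{2m}$ on it.

Let $Q$ run over the products given by \eqref{neg} for $K_\cB$, the interior of $K_\cA$, and the minus sign. Let $R$ run over those for $K_\cA$, $O$, and the plus sign. Let $\cA\subset K_\cA$ and $\cB\subset K_\cB$ be any finite subsets of $\Q(i)$ containing the points used in the $Q$, the $R$, and $S_m$. Consider any finite family of functions $f=\prod q_z^{\mu_z}$, with $\mu_a\in\{-1,0,3\}$ on $\cA$ and $\mu_b\in\{0,1\}$ on $\cB$, that contains all the functions
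\begin{equation}\label{three}
q_b/Q,\qquad RS_m/q_a,\qquad Rq_a^3\qquad(a\in\cA,\ b\in\cB).
\end{equation}

Take $\Lambda_{a,-1}\in\mathcal E_+$ and $\Lambda_{b,1},\Lambda_{a,3}\in\mathcal E_-$, and suppose that
$$
\Lambda(f)=\sum_{\mu_z\ne0}\Lambda_{z,\mu_z}\big(j_z(f/q_z^{\mu_z})\big)
$$
is non-negative on the family. Put $\alpha=\max\|\Lambda_{a,-1}\|$ and $\beta=\max\|\Lambda_{b,1}\|$. By \eqref{neg}, the first functions in \eqref{three} give $\beta=O(\alpha)$. Multiplying the argument by $S_m$ turns $\Lambda_{a,-1}$ into an element of $\mathcal E_+$ of norm at least $C^{4m}m^{-O(1)}\|\Lambda_{a,-1}\|$. The zeros of $RS_m/q_a$ contribute at most $C^{3m}m^{O(1)}\beta$. So the second functions give $\alpha\le C^{-m}m^{O(1)}\beta$. The implied constants do not depend on $m$, $\cA$, or $\cB$. We fix $m$ so large that $\alpha=\beta=0$ follows. The third functions then give $\Lambda_{a,3}=0$.

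By convex separation, there are positive weights on the family that annihilate every such $\Lambda$. The real and imaginary parts of the polar coefficients of the summands in (ii) are of the form $\Lambda(f)$. The vanishing of their weighted sums is a rational linear system, so it has a solution in positive integers. Using these as multiplicities gives (ii).

{\it Step 3: spanning.} We now specify the family. Take $d_V\ge28$ divisible by $4$ and $d_W>3d_V$ divisible by $6$, so large that the functions \eqref{three} have $\deg f^2\le d_V$ and $\deg f^{-3}\le d_W$. Up to scalars, the simple products of a given degree over a disk are Zariski dense among the polynomials of that degree. So we can choose simple products $R_i$ over $K_\cB$, of degree $d_V/2+2$, whose squares span the polynomials of degree at most $d_V+4$. We likewise choose $Q_i$ over $K_\cA$, of degree $d_W/3$, whose cubes span those of degree at most $d_W$. Include their points in $\cB$ and $\cA$, and add to $\cA$ nine generic points, with quadratics $q_1,\dots,q_9$. The family consists of \eqref{three}, all $R_i/q_a$, and all $1/Q_i$.

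The functions $f^{-3}$ span $W$. Indeed, the $1/Q_i$ give the polynomials and, by \eqref{neg}, the first and third functions in \eqref{three} give all polar parts. It remains to obtain $(g,0)$ for every $g\in V$ with $g=O(x^2)$.

The cubes of $q_1,\dots,q_7$ form a basis of the polynomials of degree at most $6$. For $q=1+c_1x+c_2x^2$, write $q^3=\sum_1^7\mu_iq_i^3$ and put $u_q=q^{-2}-\sum_1^7\mu_iq_i^{-2}$. Then $u_q=O(x^2)$, and our span contains $(Pu_{q_a},0)$ for all $a\in\cA$ and all polynomials $P$ of degree at most $d_V+4$.

None of the functions $3c_1^2-2c_2$, $c_2^{-2}$, and $q(x_0)^{-2}$, $x_0\ne0$, is a linear combination of the coefficients of $q^3$. So, by genericity, $u_{q_8}$ has a zero of order exactly $2$ at $0$, degree exactly $-4$, and all $\mu_i\ne0$, and $u_{q_9}$ vanishes at no other zero of $u_{q_8}$. Multiplied by $(q_1\cdots q_9)^2/x^2$, these two functions become coprime polynomials of degrees $30$ and at most $30$. Since $d_V+4\ge29$, their combinations with coefficients $P$ give all polynomials of degree at most $d_V+34$. We thus obtain every required $g$ whose poles are roots of $q_1\cdots q_9$. The remaining $Pu_{q_a}$ supply the other polar parts.
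\end{proof}

\section{Functions of two variables}

\subsection{Notation}
Let $p=(p_1,p_2)=s(\cos\theta,\sin\theta)$ be a point near the origin of an auxiliary plane, and put $\sigma=s^2$. {\it From now on a dot means $\partial/\partial\theta$.} A function is {\it radial} if it does not depend on $\theta$. We write $\Pol_j$ for the polynomials in $p$ of degree at most $j$, and $\Pol_{4,j}$ for those among them that are $O(s^4)$. We denote by $u_j$ the list of the real and imaginary parts of $(p_1+ip_2)^j$.

A list $v$ is {\it round} if $|v|$ is radial. It is {\it uniform} if, in addition, the 1-form $\kappa(v)=\dot v\cdot\dd v$ is rotation-invariant. Both are linear conditions on $\Gr(v)$, so we apply these words to kernels too. They are preserved by products, since $\kappa(v\otimes w)=|w|^2\kappa(v)+|v|^2\kappa(w)$ for round lists.

A Gram tensor of pairs is {\it invariant} if it is non-negative and $O(2)$-invariant, and its range consists of pairs of polynomials in $p$ whose coefficients lie in $\Q(\sigma)$ and are regular at $0$. Such tensors are closed under products. Separating the harmonics shows that each is a sum of tensors $\Gr(gu_j,hu_j)$, with $g,h\in\Q(\sigma)$ regular at $0$.

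Choose two lists $\cL,\cM$ of rational linear forms of norm $1$, no form of $\cL$ being parallel to a form of $\cM$, such that averaging over either list equals averaging over the circle for trigonometric polynomials of degree at most $2d_W$. They exist because the circle average is interior to the convex hull of the evaluation functionals, and the rational points outside any finite set are dense in the circle. Put $V_\cL=\sum_{\ell\in\cL}V(\ell)$, define $V_\cM,W_\cL,W_\cM$ similarly, and let
$$
V_0=V_\cL V_\cM+V(\sigma),\qquad W_0=W_\cL W_\cM+W(\sigma).
$$
The powers of the forms span the polynomials, so $V_\cL,V_\cM\supset\Pol_{d_V}$ and $W_\cL,W_\cM\supset\Pol_{d_W}$. We denote by $V_j$ and $W_j$ the subspaces of $V_0$ and $W_0$ that are $O(s^j)$.

\subsection{Null blocks}

\begin{definition}\label{nulldef}
A block $(B,Y)$ with entries in $V_4$ and $W_4$, respectively, is called null if $YB=0$ and $B=\tau\Pi$, where $\tau\ge0$ is radial and $\Pi$ is an orthogonal projection with the following property. The form $\langle\dot\Pi,\dd\Pi\rangle$ is the sum of a rotation-invariant form and of forms $c(\sigma)\kappa(u)$, where $c\in\Q(\sigma)$ is regular at $0$ and $u$ is a round list in $V_0$.
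\end{definition}

Let $\mathcal N$ be the set of finite sums of cross terms $\langle B,Y'\rangle$ of null blocks. It is a vector space, since we can rescale $Y$.

\begin{lemma}\label{null}
(i) Let $\ell\in\cL$ and $m\in\cM$, or vice versa. Let $g\in V$ and $h\in W$ have degrees at most $d_V-6$ and $d_W-6$. Let $g_1\in V$ and $h_1\in W$, where either $\deg g_1\le5$, or $g_1=x^j$ with $j\ge6$ and $\deg h_1\le3$. Then
$$
(\ell-\ell')^2\cdot\ell^4g(\ell)g_1(m)\cdot\ell'^4h(\ell')h_1(m')\in\mathcal N.
$$

(ii) Every $O(2)$-invariant kernel in $\Pol_{4,2d_V}\otimes\Pol_{4,2d_W}$ is congruent modulo $\mathcal N$ to a combination of the $\sigma^i\sigma'^k$ with $2\le i\le d_V$ and $2\le k\le d_W$.
\end{lemma}

\begin{proof}
Call a list $u$ a {\it sphere} if $|u|\in\Q[\sigma]$, and put $C_\pm(u)=|u|\pm\gamma(u)$. Then $C_+(u)$ is $2|u|$ times a projection $\Pi$, and
$$
C_-(u)C_+(u)=0,\quad \langle C_+(u),C_-(u')\rangle=|u||u'|-u\cdot u',\quad \langle\dot\Pi,\dd\Pi\rangle=\frac{\kappa(u)}{4|u|^2}.
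$$
For a tensor product of projections, the last form is a constant combination of those of the factors.

We use two kinds of spheres and their tensor products. For even $j$, the uniform sphere $p^{\otimes4}\otimes(1,p)^{\otimes(j-4)}$ spans $\Pol_{4,j}$. Next, the space $\Psi$ of elements of $V$ of degree at most $0$ is spanned by $1$ and the real and imaginary parts of the unimodular functions $\psi_a=(x-\bar a)/(x-a)$ and $\psi_a^2$, $a\in\cA$. For even $j\ge0$, replace the component $1$ of $(1,p)^{\otimes j}$ by a unit vector made of constants and of small multiples of these real and imaginary parts. We obtain a sphere of norm $(1+\sigma)^{j/2}$ that spans $\Psi(\ell)+\Pol_j$. We may omit some of the unimodular functions. All the projections below then have the property required in Definition \ref{nulldef}.

(i) We may assume that $g$ is a polynomial or lies in $\Psi$. Note that $\Pol_j$ is spanned by the monomials in $\ell,m$ of degree at most $j$. In each case we take
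$$
B=C_+(v)\otimes B_0,\qquad Y=\gamma(w)\otimes Y_0,\qquad Y_0B_0=0,
$$
where $w$ is a function $w_0$ times a constant vector. The cross term is then $v_0w_0'\langle B_0,Y_0'\rangle$, where $v_0$ is any element we wish of the span of $v$.

{\it Case 1: $g$ is a polynomial.} Take $B_0=ee^T$ and $Y_0=\zeta\zeta^T$, with $e=(1,p)$ and $\zeta=(\ell,-\nabla\ell)$, so that $\langle B_0,Y_0'\rangle=(\ell-\ell')^2/3$. Let $v$ span $\Pol_{4,d_V-2}(\Psi(m)+\Pol_{d_V})$, and let $w_0=\ell^4h(\ell)h_1(m)$. The entries lie in $\Pol_{4,d_V}(\Psi(m)+\Pol_{d_V})\subset V_4$ and in $W_4$.

{\it Case 2: $g\in\Psi$ and $\deg g_1\le5$.} Fix $a\in\cA$, and take $B_0=C_+(u)$ and $Y_0=C_-(u)$ with $u=(\operatorname{Re}\psi_a(\ell),\operatorname{Im}\psi_a(\ell))$. Their cross term is a non-zero multiple of $(\ell-\ell')^2/(q_a(\ell)q_a(\ell'))$. Let $\Psi_a\subset\Psi$ be obtained by omitting $\psi_a^2$, and let $v$ span $\Pol_{4,12}\Psi_a(\ell)\Psi(m)$. This space contains $v_0=\ell^4(q_ag)(\ell)g_1(m)$. Take $w_0=\ell^4(q_ah)(\ell)h_1(m)$. The entries lie in $\Pol_{4,12}\Psi(\ell)\Psi(m)\subset V_4$ and in $W_4$.

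{\it Case 3: $g\in\Psi$, $g_1=x^j$ with $j\ge6$, and $\deg h_1\le3$.} If $l\ge k$, every monomial $x^ax'^b$ with $a\le k$ and $b\le k+l$ is a sum of symmetric polynomials of degree at most $k$ in each variable, multiplied by polynomials in $x'$ of degree at most $l$. This is clear for $a\le b\le a+l$. The case $b<a$ reduces to it by adding $x^bx'^a$, and the case $b>a+l$ by adding $x^{b-l}x'^{a+l}$.

Apply this to the numerators of $x^4g$ and $h$, with $k=\deg D_V+4$ and $k+l=\deg D_W+d_W-6$. It shows that $(\ell-\ell')^2\ell^4g(\ell)h(\ell')$ is a sum of terms $\alpha(\ell')K$. Here $\alpha\Psi\subset W$, $\deg\alpha\le d_W-10$, and $K$ is a symmetric kernel over $\Psi(\ell)+\Pol_6$ that vanishes on the diagonal.

Let $u$ be a sphere spanning this space. A list $\tilde u$ with $\Gr(\tilde u)=\Gr(u)+\delta K$ is a sphere of the same norm, and the cross terms of $(C_+(u),C_-(u))$ and $(C_+(\tilde u),C_-(\tilde u))$ differ by $\delta K$. Use these two pairs as $(B_0,Y_0)$, let $v$ span $\Pol_{4,d_V}$, and take $v_0=m^j$ and $w_0=\ell^4\alpha(\ell)h_1(m)$. The entries again lie in $V_4$ and $W_4$.

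(ii) Such a kernel is a combination of the $\sigma^i\sigma'^ku_j\cdot u_j'$. For $j\ge1$, use the block $(\sigma^iC_+(u),\sigma^kC_-(u))$. If $j$ is even, take $u=u_j$. If $j$ is odd, take $u=(2u_j,\sigma^{(j-1)/2}(1-\sigma))$, for which
$$
|u||u'|-u\cdot u'=2(\sigma\sigma')^{(j-1)/2}(\sigma+\sigma')-4u_j\cdot u_j'.
$$
The degrees stay within the bounds, because the bounds are even.
\end{proof}

\subsection{The basic list}

\begin{proposition}{\bf (Splitting of the Gram tensor)}\label{base}
Let $r$ run over the functions $f_1(\ell)f_2(m)$, with $f_1,f_2\in\mathcal F$, $\ell\in\cL$, $m\in\cM$, and over sufficiently many copies of the functions $f(\sigma)$, $f\in\mathcal F$. Let $\Gamma=(G,M,H)$ be the Gram tensor of the pairs $(r^2,r^{-3})$. Then $\sum r^2$ and $\sum r^{-3}$ are radial, $G$ is uniform, and
$$
\Gamma=\Gamma_1+\Gamma_2,\qquad \Gamma_i=(G_i,M_i,H_i),
$$
where $\Gamma_1$ is invariant, $\Gamma_2\ge0$ has range $V_2\oplus W_2$, and $M_2\in\mathcal N$.
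\end{proposition}

\begin{proof}
The first assertions follow from Proposition \ref{seed}(ii) and the choice of $\cL$ and $\cM$.

{\it Step 1: one variable.} Let $\hat\Gamma$ be the Gram tensor of the pairs $(f^2,f^{-3})$. In $\Q^{\mathcal F}$, let $\Phi_1\subset\Phi_3$ be spanned by the Taylor coefficients of orders at most $1$ and $3$ of the vectors $(f^2)_f$ and $(f^{-3})_f$. Projecting these vectors onto $\Phi_1$, $\Phi_3\ominus\Phi_1$, and $\Phi_3^\perp$ gives $\hat\Gamma=\Gamma_a+\Gamma_b+\Gamma_c$. By Proposition \ref{seed}, $\Gamma_a$ and $\Gamma_b$ are polynomial, and the ranges of $\Gamma_b+\Gamma_c$ and $\Gamma_c$ consist of all the pairs in $V\oplus W$ that are $O(x^2)$ and $O(x^4)$, respectively.

Transfer from $\Gamma_c$ to $\Gamma_b$ a small non-negative tensor whose range consists of the polynomial pairs that are $O(x^4)$. The range of $\Gamma_b$ now consists of all the polynomial pairs that are $O(x^2)$. Transfer back a small multiple of the Gram tensor of $(x^2,0)$, $(x^3,0)$, $(0,x^2)$, $(0,x^3)$. We obtain $\hat\Gamma=\hat\Gamma_1+\hat\Gamma_2$, where $\hat\Gamma_1\ge0$ is polynomial, $\hat\Gamma_2\ge0$ has as range all the pairs that are $O(x^2)$, and the cross term of $\hat\Gamma_2$ is divisible by $(xx')^4$.

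Write the cross term of $\hat\Gamma$ as $\hat M=P_0+(xx')^4K(x,x')$, where $P_0$ collects the Taylor terms of order at most $3$ in $x$ or in $x'$. By Proposition \ref{seed}(ii), $P_0$ is a polynomial. On the diagonal, $\hat M=\sum f^{-1}$ and $\partial_1\hat M=-2(\sum f^{-1})_x$. So $K(x,x)$ and $\partial_1K(x,x)$ are polynomials, of degrees at most $d_W-5$ and $d_W-6$. Put
$$
\hat P=P_0+(xx')^4\big(K(x',x')+(x-x')\partial_1K(x',x')\big).
$$
Then $\hat M-\hat P$ is a sum of terms $(xx')^4(x-x')^2g(x)h(x')$, with $g,h$ as in Lemma \ref{null}(i). Both $\hat P$ and $\hat M$ are sums of terms $g_1(x)h_1(x')$ as in that lemma. For $\hat M$, the reason is that one of $f^2$ and $f^{-3}$ always has degree at most $0$.

{\it Step 2: two variables.} A subscript $\cL$ or $\cM$ means that we substitute the forms of that list and sum. The functions $f_1(\ell)f_2(m)$ have the Gram tensor $\hat\Gamma_\cL\hat\Gamma_\cM=\tilde\Gamma_1+\tilde\Gamma_2$, where $\tilde\Gamma_1=\hat\Gamma_{1\cL}\hat\Gamma_{1\cM}$ is invariant. The remainder $\tilde\Gamma_2$ dominates both $\hat\Gamma_{2\cL}\hat\Gamma_\cM$ and $\hat\Gamma_\cL\hat\Gamma_{2\cM}$, and $\hat\Gamma_2$ dominates a non-negative tensor with the same range and no cross term. So the range of $\tilde\Gamma_2$ consists of all the pairs in $V_\cL V_\cM\oplus W_\cL W_\cM$ that are $O(s^2)$. Its cross term $\tilde M_2$ lies in $V_4\otimes W_4$ and equals
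$$
(\hat M-\hat P)_\cL\hat M_\cM+\hat P_\cL(\hat M-\hat P)_\cM+(\hat P_\cL\hat P_\cM-\tilde M_1).
$$
Lemma \ref{null}(i) applies to the first two terms, and Lemma \ref{null}(ii) to the third. Thus $\tilde M_2-R\in\mathcal N$ for a kernel $R(\sigma,\sigma')$ as described there.

Choose $\Delta\ge0$ with the same range as $\hat\Gamma_2$, no cross term, and $2\Delta\le\hat\Gamma$. If we take $k$ copies of the $f(\sigma)$, with $k$ large, then
$$
\Gamma_1=\tilde\Gamma_1+k(\hat\Gamma-\Delta)(\sigma)+(0,R,0),\qquad
\Gamma_2=\tilde\Gamma_2+k\Delta(\sigma)-(0,R,0)
$$
have the stated properties.
\end{proof}

\section{Tensor powers}

The null blocks reproduce the cross term $M_2$, but the other two components of their Gram tensor may exceed $G_2$ and $H_2$. We remedy this by passing to the products of $N$ functions of the basic list, whose Gram tensor is $\Gamma^N$. Put
$$
\cV=V_2V_0^{N-1},\qquad \cW=W_2W_0^{N-1}.
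$$

\begin{proposition}{\bf (Decomposition with a surplus)}\label{power}
For all large $N$,
$$
\Gamma^N=\Gamma_1^N+\sum\Gr(B,Y)+(G^\circ,0,H^\circ),
$$
where $G^\circ,H^\circ\ge0$ have ranges $\cV,\cW$. The sum runs over finitely many blocks of the form
\begin{equation}\label{mainblock}
B=(\beta+\gamma(v))\otimes B_*,\qquad Y=\gamma(w)\otimes Y_*,
\end{equation}
with entries in $\cV$ and $\cW$. Here $(B_*,Y_*)$ is null, $v$ is a uniform list in $V_0^{N-1}$, and $\beta\in\Q(\sigma)$ is regular at $0$, with $\beta>|v|$ near $0$.
\end{proposition}

\begin{proof}
Fix null blocks whose total Gram tensor is $(G_*,M_2,H_*)$. After multiplying the $B_*$ and dividing the $Y_*$ by a large constant, we have $H_*\le H_2/2$ and $G_*\le CG_2$. Fix $\rho\in(0,1)$ with $(\rho G_2,M_2,\rho H_2)\ge0$. For $1\le k\le N$, choose lists with
$$
\Gr(v_k,w_k)=\binom Nk\Gamma_1^{N-k}(\rho G_2,M_2,\rho H_2)^{k-1}.
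$$
The $v_k$ are uniform, since $G_1$ and $G_2=G-G_1$ are. We use the blocks \eqref{mainblock} for all $k$ and all the fixed null blocks. Their cross terms add up to $M^N-M_1^N$, and their third components to at most $(H^N-H_1^N)/2$.

Put $S_k=\binom NkG_1^{N-k}G_2^k$ and $S=\sum_{k\ge1}S_k=G^N-G_1^N$. The range of $S$ is $\cV$, and that of $H^N-H_1^N$ is $\cW$. We have $\Gr(v_k)G_*\le C\rho^{k-1}S_k\le S_k/4$ for $k>k_0$, where $k_0$ does not depend on $N$.

For the remaining $k$ we use the order of vanishing. Taylor expansion of each factor shows that $V_4\subset V_2^2V_0$. Since $V_0=V_2+\Pol_1$ and $\Pol_3\subset V_0$, it follows that $V_4V_0^3\subset V_2^2V_0^2$. Therefore $G_*G_1^3\le C_1G_2^2(G_1+G_2)^2$, and
$$
\Gr(v_k)G_*\le O(1/N)\,(S_{k+1}+S_{k+2}+S_{k+3}),\qquad k\le k_0.
$$

For $k=1$, take $\beta=c\,v_1\cdot v_1(0)$ with $2\le c|v_1(0)|\le3$. This function is radial, exceeds $|v_1|$ near $0$, and satisfies $\beta\beta'\le9\Gr(v_1)$. For $k\ge2$ we have $v_k(0)=0$, and we take for $\beta$ a small positive constant, chosen after $N$. Since $V_4\subset\cV$, the first components then add up to at most $S/2$.
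\end{proof}

\part{\rm THE MOTION}

We now let $p=s(\cos\varepsilon t,\sin\varepsilon t)$, with $s$ and $\varepsilon$ small. Moving the blocks requires small additional forces, which must not alter the cross term.

\section{Slowly turning blocks}

\subsection{A single block}
We allow $A$ to be Hermitian and $Z$ to be complex, with $B=ZZ^*$. Replacing $i$ by the real matrix $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ then gives a real solvable pair, in which $B$ becomes $B\oplus B$.

\begin{lemma}\label{turn}
Let $B=(\beta+\gamma(v))\otimes\tau\Pi$, where $v$ is round, $\beta>|v|$ and $\tau\ge0$ are radial, and $\Pi$ is a real orthogonal projection. Put $U=\gamma(v)/(2\beta)$, $\beta_0=(\beta^2-|v|^2)^{1/2}$, $R=\gamma_0(\beta-\gamma(v))/\beta_0$, and
\begin{align*}
\Omega&=\dot UR\otimes1+R\otimes\dot\Pi\Pi-R^T\otimes\Pi\dot\Pi,\\
\Theta&=-(\ddot U+\dot U^2)\otimes1-2\dot U\otimes\dot\Pi-1\otimes(\ddot\Pi+\dot\Pi^2),\\
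\mathcal K&=\tau\langle\Pi,1\rangle\kappa(v)/(2\beta)+\beta\tau\langle\dot\Pi,\dd\Pi\rangle.
\end{align*}
Then $\Omega$ is antisymmetric, $\Theta$ is symmetric, and $(B,\ \omega^2-2i\omega\varepsilon\Omega+\varepsilon^2\Theta)$ is solvable for all real $\omega$ and $\varepsilon$. Moreover,
\begin{equation}\label{jet}
\langle B,\Theta\rangle=\tfrac12\mathcal K(\partial_\theta),\qquad
\langle\dd B,\Theta\rangle=\tfrac12\dd\big(\mathcal K(\partial_\theta)\big)-\dot{\mathcal K},
\end{equation}
where $\dot{\mathcal K}$ is the Lie derivative along $\partial_\theta$.
\end{lemma}

\begin{proof}
Since $v\cdot\dot v=0$, the matrices $\gamma(\dot v),\gamma_0,\gamma(v)$ anticommute, so $\dot UR$ is antisymmetric. The projections $\Pi_\pm=\frac12+U\pm\beta_0\gamma_0/(2\beta)$ and $P_\pm=\Pi_\pm\otimes\Pi$ satisfy $B=\beta\tau(P_++P_-)$, and $R=\pm1$ on the range of $\Pi_\pm$.

For any path of projections $P$, the equation $\dot X=\dot PX$ transports orthonormal frames of the range. Let $X_\pm$ be the tensor product of such frames for $\Pi_\pm$ and $\Pi$. It is such a frame for $P_\pm$. Using $\Pi\dot\Pi\Pi=0$, we find $\dot X_\pm=\pm\Omega X_\pm$ and $\ddot X_\pm=-\Theta X_\pm$. Hence $Z=\sqrt{\beta\tau}\,(e^{i\omega t}X_+,e^{-i\omega t}X_-)$ solves the equation.

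For $P=P_\pm$ we have $\Theta P=-(\ddot P+\dot P^2)P$. The derivatives of $P$ exchange its range and kernel, so $\langle P,\Theta\rangle=\frac12\langle\dot P,\dot P\rangle$ and $\langle\dd P,\Theta\rangle=-\langle\dd P,\ddot P\rangle$. Since $\mathcal K=\beta\tau\sum_\pm\langle\dot P_\pm,\dd P_\pm\rangle$, we obtain \eqref{jet}.
\end{proof}

\subsection{The whole list of blocks}

\begin{proposition}{\bf (Moving blocks)}\label{model}
For large $N$ there are a list of blocks $(B,Y)$, finitely many $w_i\in\cW$, and lists $E_i$ of constant rational symmetric matrices of the same sizes as the blocks, such that, for small $s>0$:

(i) $B\ge0$, $YB=0$, all entries are $O(s)$, and all traces are radial;

(ii) $\Gamma^N-\Gr(B,Y)-(0,0,H^\circ)$ is a sum of tensor products of radial pairs;

(iii) $\langle1,E_i\rangle=\langle B,E_i\rangle=0$ and $\langle Y,E_i\rangle\in\cW$;

(iv) for $\lambda>0$ and small $\varepsilon$, every block of $(B,\lambda+\sum c_iw_iE_i)$ is solvable, where the numbers $c_i(s,\lambda,\varepsilon)$ are smooth in $(\lambda,\varepsilon)$ and vanish for $\varepsilon=0$.
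\end{proposition}

\begin{proof}
{\it Step 1: the blocks.} We begin with the blocks \eqref{mainblock}. Let $u$ run over the finitely many round lists that Definition \ref{nulldef} attaches to their null blocks. Choose lists $b$ and $v$ with $\Gr(b)=G$ and $\Gr(v)=G_2G^{N-3}$. We add the following blocks, all with $Y=0$:
\begin{equation}\label{extra}
\delta(K\sigma+\gamma(v))\otimes bb^T,\qquad \beta_u+\gamma(\delta\sigma u),\qquad K\sigma+\gamma(v^\circ).
\end{equation}
The entries of the first block and of the lists $\sigma u$ lie in $\cV$. So, for small $\delta$, we can subtract from $G^\circ$ the Gram tensors of the first block and of the lists $\delta\sigma u$, and write the remainder as $\Gr(v^\circ)$. The list $v^\circ$ is round, since all the other kernels involved are. As $v$ and $v^\circ$ are $O(\sigma)$, Lemma \ref{turn} applies for a large constant $K$, provided that $\beta_u=K\sigma+O(\sigma^2)$ is radial.

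Modulo rotation-invariant forms, a block \eqref{mainblock} has $\mathcal K=\sum O(\sigma^2)\kappa(u)$, because its $\tau$ is $O(\sigma^2)$. The first block in \eqref{extra} has $\mathcal K=0$ in the same sense. Since $G^N-G_1^N$ is uniform, we also have $\kappa(v^\circ)=\sum(O(\sigma^4)-\delta^2\sigma^2)\kappa(u)$. The sum of all the forms $\mathcal K$ is thus a rotation-invariant form plus
$$
\sum_u\Big(c_u(\sigma)+\frac{\delta^2\sigma^2}2\Big(\frac1{\beta_u}-\frac1{K\sigma}\Big)\Big)\kappa(u),
$$
with rational $c_u=O(\sigma^2)$. We define $\beta_u\in\Q(\sigma)$ by making these coefficients vanish. Then $\beta_u=K\sigma+O(\sigma^2)$, as needed.

Let $T=\sum\langle B,\Theta'\rangle$, summed over \eqref{mainblock} and \eqref{extra}. By \eqref{jet}, there is $c\in\Q(\sigma)$, with $c\ge0$ and $c=O(\sigma)$, such that $T-c(\sigma)$ vanishes to second order on the diagonal $p=p'$.

{\it Step 2: heights.} Let $\mathcal R$ be the $\Q(\sigma)$-algebra generated by $V_0$. Its elements are functions on the conic $p_1^2+p_2^2=\sigma$ over $\Q(\sigma)$. Their poles lie at the two points at infinity and at the zeros of the $q_a(\ell)$, with $a\in\cA$ and $\ell\in\cL\cup\cM$. Distinct lines meet this conic in distinct points. Say that an element has {\it height} at most $D$ if its poles have order at most $2d_VD$ at infinity and at most $2D$ elsewhere. The elements of $V_0$ have height at most $1$, heights are subadditive under products, and $\partial_\theta$ adds at most $1$.

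By partial fractions, an element of height at most $D$ is a $\Q(\sigma)$-combination of polynomials of degree at most $2d_VD$ and of functions $g_1g(\ell)/q_a(\ell)^{2D}$, where $g_1\in\Pol_1$ and $g$ is a polynomial of degree less than $4D$. Recall that $d_W>3d_V$, that $q_a^9$ divides $D_W$, and that $\sigma\in W_2$. So, for any fixed $C$ and large $N$,
\begin{equation}\label{height}
\text{every element of height at most $3N+C$ lies in }\Q(\sigma)\cW.
\end{equation}
The entries of the matrices $\Theta$ and $\beta_0\Omega$ have height at most $2N+O(1)$.

{\it Step 3: the kernel $T$.} Let $\mathcal J$ be the span of the kernels
\begin{equation}\label{gens}
g\,(g_1-g_1')(g_2-g_2')\,h'\qquad\text{and}\qquad g_*(\sigma)(\sigma-\sigma')^2h',
\end{equation}
where $g\in V_2V_0^{N-3}$, $g_1,g_2\in V_0$, $h\in\mathcal R$, and $g_*\in\Q(\sigma)$ vanishes at $0$. Put $z=\sigma/\sigma'$ and $\chi=z^2(3-2z)$, so that $1-\chi=(1-z)^2(1+2z)$. For a function $F$, let $JF=F'+\dd F'(p-p')$ be its linear Taylor polynomial at $p'$. We claim that
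\begin{equation}\label{taylor}
F-\chi JF\in\mathcal J,
\end{equation}
with coefficients $h$ of height at most $N+O(1)$, if $F\in\cV$ or if $F\in\Q(\sigma)$ vanishes at $0$.

In the second case, $(1-\chi)F\in\mathcal J$. Also, $F-JF$ is $F_\sigma(\sigma')|p-p'|^2$ plus $(\sigma-\sigma')^2$ times a finite sum of products of rational functions of $\sigma$ and of $\sigma'$ that are regular at $0$. Since $\chi$ is divisible by $\sigma^2$, we get $\chi(F-JF)\in\mathcal J$.

In the first case, let $F=g_0g_1\cdots g_{N-1}$ with $g_0\in V_2$ and $g_i\in V_0$. Substitute $g_i=g_i'+(g_i-g_i')$ for $i\ge1$ and expand. The terms with at least two differences lie in $\mathcal J$. The sum $F_1$ of the others belongs to $V_2V_0\otimes\mathcal R$, so $(1-\chi)F_1\in\mathcal J$. Furthermore, $F_1-JF$ is a sum of terms $g_i-Jg_i$ and $(g_0-g_0')(g_i-g_i')$, multiplied by fewer than $N$ of the $g_j'$. The $\Q$-algebra generated by $V_0$ is a localization of $\Q[p]$, so $g_i-Jg_i$ lies in the square of the ideal of the diagonal. It is therefore a combination of products of two differences of elements of $V_0$, with coefficients in $V_0^C\otimes V_0^C$, where $C$ depends only on $V_0$. As $\chi$ supplies a factor in $V_2$, we get $\chi(F_1-JF)\in\mathcal J$ for large $N$. This proves \eqref{taylor}.

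Apply \eqref{taylor} to the first factors of the tensor $T-c(\sigma)$. Its linear Taylor polynomial vanishes, so $T-c(\sigma)\in\mathcal J$, with coefficients of height at most $3N+O(1)$.

{\it Step 4: cancelling $T$.} Each kernel \eqref{gens} has the form $\langle B,X'\rangle$ with $X$ symmetric and $XB=0$. For the first kind, use the first block in \eqref{extra}. Since $b$ spans $V_0$, which contains $1$, there are vectors $\zeta_i$, affine in $g_i$, with $b\cdot\zeta_i'=g_i-g_i'$. Take $X=h\gamma(e)\otimes(\zeta_1\zeta_2^T+\zeta_2\zeta_1^T)$ with a suitable constant vector $e$. For the second kind, add a block $B=|g_*|(1,\sigma)(1,\sigma)^T$, $Y=0$, and take $X=\pm2h(\sigma,-1)(\sigma,-1)^T$. Subtracting these matrices from the corresponding $\Theta$, taken as $0$ on the new blocks, preserves solvability and reduces $T$ to $c(\sigma)$.

Add the scalar block $(c,0)$ with $\Theta=-1$, which is solvable for $\varepsilon^2<\lambda$. Add also the scalar block $(0,0)$, and give it the $\Theta$ that makes the sum of the normalized traces vanish. For the whole list we now have $\langle B,\Theta'\rangle=0$ and $\langle1,\Theta\rangle=0$.

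{\it Step 5: the invariant part.} Write $\Gamma_1^N$ as a sum of tensors $\Gr(gu_j,hu_j)$ with $g\ge0$ for small $s$. For each term with $j\ge1$, add the block
$$
B=g\,(\gamma(u_j)+s^j),\qquad Y=h\,(\gamma(u_j)-s^j).
$$
Now (i) and (ii) hold. The projection $\Pi=\frac12(1+\gamma(u_j)/s^j)$ has constant $\Omega=[\dot\Pi,\Pi]$, and its transported frame satisfies $\dot X=\Omega X$ and $\ddot X=-j^2X/4$. So $(B,\lambda-2i\omega\varepsilon\Omega)$ is solvable with $\omega^2=\lambda-\varepsilon^2j^2/4$, and we put $\Theta=0$ on these blocks. On the blocks of Step 1 we take $\omega^2=\lambda$.

Pass to real matrices by doubling every block. Consider the rational lists $E$ with $\langle1,E\rangle=\langle B,E\rangle=0$ that are also orthogonal to $Y$ on each block of this step. They form a vector space and satisfy (iii). The list $\Theta$ takes its values in the real span of this space. So does each term $i\Omega$, which is orthogonal to every doubled real matrix. Expanding in a basis of this space and using \eqref{height}, we obtain (iv).
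\end{proof}

\section{Solutions with constant moment of inertia}

\begin{theorem}{\bf (Saari's conjecture fails in high dimensions)}\label{main}
There is an integer $n_0$ such that, for every $n\ge n_0$, the Newtonian problem of $n$ equal positive masses in $\R^{2n-2}$ has a collision-free solution, defined for all time, whose moment of inertia is constant and whose mutual distances are periodic and not all constant.
\end{theorem}

\begin{proof}
Fix $N$ as in Proposition \ref{model}, and let $r$ run over the products of $N$ functions of the basic list.

{\it Step 1: the distances.} For an integer $k$ chosen below, introduce real parameters $h_{ij}$, where $i$ indexes the $E_i$ and $1\le j\le k$. Let $h_\alpha$ run over these parameters and the number $1$. We work on the domain $|h_{ij}-1|<s$, with $s>0$ small, and let $L$ be the $\Q$-vector space of pairs of real functions of $(p,h)$. Radial still means independent of $\theta$. To a distance $\rho$ we attach the element $(1-\rho^2,1-\rho^{-3})$ of $L$.

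The sums $\sum r^2$ and $\sum r^{-3}$ are radial. So, by Proposition \ref{model}(ii), the centred Gram tensor attached to the list $(h_\alpha r)_r$ is
\begin{equation}\label{alpha}
\Gr(h_\alpha^2B,h_\alpha^{-3}Y)+(0,0,H_\alpha)+\Delta_\alpha,
\end{equation}
where $H_\alpha\ge0$ has range $h_\alpha^{-3}\cW$ and $\Delta_\alpha$ involves only radial functions. All the other tensors in this identity involve only functions that are $O(s)$. Hence $\Delta_\alpha$ is a tensor over the span of finitely many pairs $(a_l,0)$ and $(0,a_l)$, with radial $a_l(s,h_\alpha)=O(s)$.

Put $a_0=0$ and $z_l=(s^{1/2}+a_l)^{1/2}$, and consider the radial distances $f(z_l)$, $f\in\mathcal F$. By Proposition \ref{seed}(i), the range of their centred Gram tensor contains $(z_l^2,0)$ and $(0,z_l^2)$, hence $(a_l,0)$ and $(0,a_l)$. We take so many copies of them that this tensor dominates $-\Delta_\alpha$. The construction is the same for every $\alpha$, so the total number of distances is $O(k)$. Fix $k$ so that this number is at most $2^k$, and complete the list to $2^k$ terms with distances equal to $1$.

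The centred Gram tensor of a union is the sum of those of its parts plus a non-negative tensor formed from their means, which here are radial. The centred Gram tensor of the whole list is therefore
\begin{equation}\label{total}
\sum_\alpha\Gr(h_\alpha^2B,h_\alpha^{-3}Y)+\Big(0,0,\sum_\alpha H_\alpha\Big)+\Delta,
\end{equation}
where $\Delta$ is the Gram tensor of radial pairs $(b,y)$ that tend to $0$ with $s$.

We may assume that every $b$ is positive. Indeed, each $b/s^{1/4}$ has a limit as $s\to0$, and these limits are not all zero, because $f_x(0)$ is not constant on $\mathcal F$. Rotating two pairs by the angle with cosine $3/5$ preserves $\Delta$. Such rotations make all the limits non-zero, and changes of sign make them positive.

{\it Step 2: the matrices $P_j$.} For each $j$, take the blocks
\begin{equation}\label{level}
\Big(h_\alpha^2B,\ \ h_\alpha^{-3}Y+\delta\sum_i(h_{ij}^{-3}-1)w_iE_i\Big)
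\end{equation}
for all $\alpha$, together with the scalar blocks $(b,y)$. By Proposition \ref{model}(iii), the terms with $\delta$ change only the third component of the Gram tensor, and the change is a tensor over the range of $\sum H_\alpha$. For small $\delta$ we can thus add a block $(0,\gamma(w))$ so that the total Gram tensor is exactly \eqref{total}.

The sum $\tau\in L$ of the normalized traces is radial, and its first component is non-negative. Add the scalar block $\tau/(m-1)$ and zero blocks, so that there are $m^2$ blocks in all. Replace the blocks by direct sums of copies of themselves, all of one size. Let $\hat P_j$ be their direct sum and $\bar\tau$ its normalized trace, and put $P_j=\hat P_j-\bar\tau$. Subtracting $\bar\tau=\tau/(m(m-1))$ from every block removes $\tau\otimes\tau/(m-1)^2$ from the total Gram tensor, which is what the last scalar block added. So $P_j$ is traceless, and the Gram tensor of its entries is a positive multiple of \eqref{total}.

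{\it Step 3: the configuration.} Proposition \ref{unsigned} gives a matrix $T=(T^B,T^Y)$ of some size $\nu$. Let $\eta_j$ be its scale as a model of $P_j$. The size $\nu$, the scales, and the conjugating matrices do not depend on $p$ or $h$.

Let $C$ be the symmetric matrix that acts on $F_{j-1}\ominus F_j$ as the first component of $\eta_j\bar\tau$, and on $F_k$ as the scalar that cancels $T^B$ on $F_k\cap{\bf 1}^\perp$. It is a radial combination of the averaging operators of the partitions $\mathcal P_j$. Such combinations are exactly the radial matrices that vanish between different cells of $\mathcal P_k$ and whose other entries depend only on the least $j$ for which the two indices share a cell of $\mathcal P_j$.

Put ${\bf B}=T^B+C$ and $\rho_{ab}=(1-{\bf B}_{ab})^{1/2}$ for $a\ne b$. All the entries of $\bf B$ tend to $0$ with $s$, and its diagonal entries are equal and radial. By Proposition \ref{unsigned}(i), $T$ and $C$ have disjoint supports. Hence $1-\rho_{ab}^{-3}=T^Y_{ab}+\tilde C_{ab}$, where $\tilde C$ is another radial combination of the averaging operators, with zero diagonal. By Proposition \ref{unsigned}(iii), the rows of $\bf B$ have a common radial sum $b_0$, and those of $T^Y+\tilde C$ a common radial sum $y_0$. The matrix $\bf A$ of Criterion \ref{crit} is
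$$
{\bf A}=(\nu-y_0)-{\bf J}+T^Y+\tilde C,
$$
and its diagonal is radial.

Let $n\ge n_0=2\nu+2$, and let $\mu$ be as in Criterion \ref{crit}. On ${\bf 1}^\perp$, a constant orthogonal conjugation turns $({\bf B},{\bf A}+\mu)$ into a direct sum of copies of the pairs $\eta_j\hat P_j+(0,\lambda_j)$ and of radial scalar pairs with non-negative first component. The scalars $\lambda_j(s,h)$, and the second components of these scalar pairs, are radial, smooth in $h$, and equal to $\nu+\mu+o(1)$ as $s\to0$.

{\it Step 4: the parameters.} Fix a small $s$ such that some $r$ is not constant on the circle $|p|=s$. This is possible because the functions $r$ are rational and not all radial. Consider the equations
$$
\eta_j\delta\,(h_{ij}^{-3}-1)=c_i\big(s,\lambda_j(s,h),\varepsilon\big)\qquad\text{for all }i,j.
$$
At $\varepsilon=0$ the right-hand sides vanish identically in $h$. By the implicit function theorem, for small $\varepsilon\ne0$ there is a solution with $|h_{ij}-1|<s$.

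Let $p=s(\cos\varepsilon t,\sin\varepsilon t)$, so that all radial quantities are constant. The blocks \eqref{level} now give the pairs
$$
\Big(\eta_jh_\alpha^2B,\ \ \lambda_j+\sum_ic_iw_iE_i+\eta_jh_\alpha^{-3}Y\Big),
$$
which are solvable by Proposition \ref{model}(iv), since $YB=0$. Every other block either has first component $0$, or is a constant scalar pair with non-negative first and positive second component. These are solvable too.

Criterion \ref{crit} now gives a solution with constant $I$. Its mutual distances have period $2\pi/|\varepsilon|$, and they include the non-constant function $r(p(t))$. A change of the unit of time gives any common value of the masses.
\end{proof}

\part{\rm CONCLUSIONS}

We close with two consequences of Theorem \ref{main} and with the questions it leaves open.

\section{Homographic and partially rigid motions}

Saari's homographic conjecture states that a solution is homographic if $UI^{1/2}$ is constant, where $U$ is the force function, \cite{DFPS}. Along our solutions $I$ is constant, hence so is $U$, while the shape changes. This conjecture therefore fails as well for $n\ge n_0$ in $\R^{2n-2}$.

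Moeckel calls a solution partially rigid if some, but not all, of its mutual distances are constant. He asks for the least number $\rho(n,d)$ of constant distances that forces a relative equilibrium, and suggests that it may always be $1$, \cite{Moe3}. Our solutions are partially rigid, since only distances between the $2\nu$ bodies of the binaries can vary. As $\nu$ does not depend on $n$, we even have
$$
\rho(n,2n-2)>\binom n2-\binom{2\nu}2\qquad\text{for all }n\ge n_0.
$$

\section{Future perspectives}

Each binary needs a plane of its own, so our construction says nothing about Saari's conjecture in $\R^2$ or $\R^3$. It does show that a proof for all $n$ in those spaces must use the dimension. It would be interesting to know whether counterexamples with arbitrarily many bodies exist in one fixed dimension, and to find the least number of bodies in a counterexample. By \cite{Moe2}, this number is at least $4$.

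\end{document}
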